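\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
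\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}

\title[The asymptotic Hecke category and almost characters]{The center of the asymptotic Hecke category and Lusztig's conjecture on almost characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a finite field, with Frobenius map $F$. In the 1980s, Lusztig conjectured that the characteristic functions of the $F$-stable character sheaves on $G$ agree, up to scalars, with the almost characters of $G^F$. Shoji proved this when the center of $G$ is connected. For disconnected center it was known for some families of classical groups. Later, Lusztig identified both the character sheaves and the representations of $G^F$ with (twisted) centers of asymptotic Hecke categories.

In this paper, we prove the conjecture for every connected reductive group over every finite field. We show moreover that the matrix expressing characteristic functions in terms of irreducible characters is, up to explicit signs, the normalized crossed $S$-matrix of the center of the asymptotic Hecke category. No scalar is left undetermined. The proof combines a fixed point formula for pairs of commuting Hecke correspondences with the relative hard Lefschetz theorem.
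\end{abstract}

\maketitle

\section{Introduction}

Determining the character tables of the finite reductive groups is a basic problem in the theory of finite groups. Let $G$ be a connected reductive group over $\overline{\mathbb{F}}_q$ with an $\mathbb{F}_q$-structure, and let $F$ be the Frobenius map. The space of class functions on $G^F$ has two distinguished orthogonal bases. One consists of the irreducible characters. The other consists of the characteristic functions of Lusztig's $F$-stable character sheaves \cite{CS}.

The values of the second basis are accessible through geometry. Lusztig's strategy for computing the first basis is therefore to find the transition matrix between the two. He predicted that it is a nonabelian Fourier transform, as introduced in \cite{Lu84}. We refer to \cite{GM} for an account of this program.

\subsection{The conjecture and its background}

The prediction can be stated without parametrizing either basis. Let $m\geq 1$. An $F$-stable irreducible character of $G^{F^m}$ extends to a character $\tilde\rho$ of $G^{F^m}\rtimes\ZZ/m$, where the generator acts by $F$. Its \emph{Shintani descent} is the class function on $G^F$ given by
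\[
F^m(x)x^{-1}\longmapsto \tilde\rho\bigl(x^{-1}F(x)\cdot F\bigr).
\]
For sufficiently divisible $m$, these functions are the \emph{almost characters} of $G^F$. This description, due to Kawanaka \cite{Kaw} and Shoji \cite{Sh92}, applies also when the center of $G$ is disconnected.

\begin{conjecture}[Lusztig]\label{conj}
There is $m_0\geq1$ such that, for every positive multiple $m$ of $m_0$, the Shintani descents of the $F$-stable irreducible characters of $G^{F^m}$ agree, up to scalars, with the characteristic functions of the $F$-stable character sheaves on $G$.
\end{conjecture}

Shoji \cite{Sh95} proved the conjecture for groups with connected center (see \cite{Lu12} for small characteristic). For disconnected center there are results of Bonnaf\'e \cite{Bon} and Shoji \cite{Sh06} in type $A$, and of Waldspurger \cite{Wal} for symplectic and orthogonal groups, under restrictions on $q$. As far as we know, the general case has remained open, for example for spin groups and for simply connected groups of types $E_6$ and $E_7$. Even for connected center, the scalars have been determined one type at a time.

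The conjecture has a categorical counterpart. Both bases are partitioned by two-sided cells $c$. Each cell has an \emph{asymptotic Hecke category} $\cC^c$, on which $\sigma=F^*$ acts when $c$ is $F$-stable. Lusztig \cite{Lu15,Lu16,Lu17} showed that the character sheaves in $c$ are the simple objects of the Drinfeld center $\cZ(\cC^c)$. He also showed that the irreducible representations of $G^F$ in $c$ are the simple objects of the twisted center $\cZ_\sigma(\cC^c)$.

For unipotent cells, one sees by comparing explicit matrices that the $S$-matrix of $\cZ(\cC^c)$ is the Fourier matrix. Rogel and Thiel \cite{RT} review this comparison and carry it over to dihedral groups. The comparison does not explain why a braiding should govern character values. For unipotent groups, Deshpande \cite{De16,De17} proved that characteristic functions are almost characters and that the transition matrix is a crossed $S$-matrix. His results are the model for ours.

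\subsection{Results in this paper}

Our first result is the following.

\begin{theorem}\label{thm:shintani}
Conjecture \ref{conj} holds for every connected reductive group $G$ and every $q$.
\end{theorem}

The second gives the transition matrix itself. We shift character sheaves $A$ so that $A[\dim G]$ is perverse.

\begin{theorem}\label{thm:matrix}
Let $A$ be a character sheaf in the cell $c$, with an isomorphism $\kappa\colon F^*A\to A$. Then
\begin{equation}\label{eq:main}
\chi_{A,\kappa}=\frac{\varepsilon_A}{D}\sum_{\rho}\varepsilon_\rho\,S(A,\rho)\,\rho ,
\end{equation}
where $\rho$ runs over the irreducible characters of $G^F$ in $c$.
\end{theorem}

Here $D^2$ is the global dimension of $\cZ(\cC^c)$, and $S(A,\rho)$ is the trace of the double braiding of the corresponding central objects, twisted by $\kappa$ (Definition \ref{def:S}). The signs $\varepsilon_A$ and $\varepsilon_\rho$ record the parity of a cohomological degree (Section \ref{sub:sheaves}). The labels in \eqref{eq:main} are those given by Lusztig's categorical equivalences. We do not compare them with the older combinatorial labels, and Theorem \ref{thm:shintani} does not depend on any labels.

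The proof has two steps. A morphism $\varphi\colon\sigma L*K\to K*L$ in the Hecke category defines an operator on the Deligne--Lusztig cohomology attached to $K$. It also defines a Frobenius structure on the complex on $G$ induced from $L$. We first show that the two resulting class functions are equal. This is an instance of the symmetry of secondary traces, an idea of Ben-Zvi and Nadler \cite{BZN}; we prove it directly by intersection theory.

Both traces involve all cohomological degrees, whereas $\cC^c$ sees only one. In the second step we choose $\varphi$ divisible by a high power of an ample class. This forces both traces into the lowest degree, and by relative hard Lefschetz every morphism of $\cC^c$ of this shape has such a lift. The use of the ample class is inspired by Elias and Williamson \cite{EW}. Our argument does not distinguish types, although the theorems of Lusztig that it uses rest on the classification. Reeves \cite{Ree} has recently rederived the classification of unipotent representations of split groups from the categorical trace of Frobenius; we do not use his work.

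In Section \ref{sec:hecke} we recall the asymptotic Hecke category, and in Section \ref{sec:center} its center. Section \ref{sec:fixed} contains the fixed point formula. The two theorems are proved in Section \ref{sec:almost}.

\section{The asymptotic Hecke category}\label{sec:hecke}

We need the monodromic Hecke category in order to reach all characters of $G^F$. The facts recalled in this section can be found in \cite{Lu16,LY}. We fix a prime $\ell\nmid q$, identify $\overline{\mathbb{Q}}_\ell$ with $\CC$, and trivialize the Tate twist.

\subsection{The monodromic Hecke category}

Choose an $F$-stable Borel subgroup $B=TU$ with $T$ an $F$-stable maximal torus. Let $W$ be the Weyl group, with length function $|w|$. Only finitely many Kummer local systems on $T$ have an $F$-stable $W$-orbit. Fix $n$ prime to $q$ and divisible by all their orders.

Let $B_n=T\ltimes U$, where $t$ acts through $t^n$, and map it to $B$ by $(t,u)\mapsto t^nu$. Then $\cB=[G/B_n]$ is a smooth proper Deligne--Mumford stack. It is a $T[n]$-gerbe over $G/B$, and we put $d=\dim\cB$. The $G$-equivariant derived category of $\cB\times\cB$ is monoidal under
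\[
K*L=\mathrm{pr}_{13*}(\mathrm{pr}_{12}^*K\otimes \mathrm{pr}_{23}^*L),\qquad \one=\Delta_*\CC .
\]
It is the direct sum of the monodromic Hecke categories of \cite{LY} for local systems of order dividing $n$. Pullback by $F$ is a monoidal autoequivalence $\sigma$.

For $w\in W$ and a character $\lambda$ of $T[n]$ there is an intersection complex $\IC_{w,\lambda}$. We normalize it to be a local system in degree $0$ on the orbit of $w$. Sums of even shifts of these complexes are closed under convolution, and have no extensions of odd degree.

To avoid signs, we adjoin a formal shift. Let $\cH$ be the graded category of finite sums of objects $K(i)$, where $K$ is such an even complex and $i\in\ZZ$, with
\[
\Hom^j(K(i),L(i'))=\Hom(K,L[j+i'-i]),\qquad K(i)*L(i')=(K*L)(i+i').
\]
Put $B_{w,\lambda}=\IC_{w,\lambda}(|w|)$. There are no morphisms of negative degree between these objects, and in degree $0$ they are the simple objects of a semisimple category. Every $K\in\cH$ is isomorphic to $\bigoplus_iH^i(K)(-i)$, where the perverse cohomology $H^i(K)$ is a sum of objects $B_{w,\lambda}$. Every $K$ has a two-sided dual $K^\vee$.

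\begin{construction}\label{con:spans}
A \emph{span} is a smooth proper equidimensional Deligne--Mumford stack $P$ over $\mathbb{F}_q$ with a $G$-action and an equivariant map $(s,t)\colon P\to\cB\times\cB$. The maps $s$ and $t$ are smooth by homogeneity. Put $K_P=(s,t)_*\CC$. The Frobenius of $P$ identifies $\sigma K_P$ with $K_P$, and $K_P*K_Q=K_{PQ}$ for $PQ=P\times_\cB Q$. Let $P^\vee$ be $P$ with $s$ and $t$ exchanged. The dual of $K_P$ is $K_{P^\vee}[2\dim P-2d]$, with evaluation given by the fundamental class of the diagonal $P\to P^\vee P$.

Every $\IC_{w,\lambda}$ is a direct summand of some $K_P$. Indeed, the orbit of a simple reflection in $\cB\times\cB$ has a finite \'etale cover on which all its equivariant local systems become trivial, obtained by passing to the identity component of the stabilizer. The normalization of the orbit closure in this cover is a bundle of smooth curves over $\cB$. Let $P_1$ be the disjoint union of these normalizations, and take $P=P_1^{|w|}$.
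\end{construction}

\subsection{Construction of the asymptotic Hecke category}\label{sub:asymptotic}

Write $B'\leq B''$ if a shift of $B'$ is a summand of $K*B''*L$ for some $K,L$. The equivalence classes of this preorder on the objects $B_{w,\lambda}$ are the \emph{two-sided cells}. Fix a cell $c$, and let $a$ be its $a$-value.

\begin{construction}
Let $\cH_c$ be the quotient of $\cH$ by the tensor ideal generated by the cells $c'\not\geq c$. Let $\cC=\cC^c$ consist of the sums of objects of $c$, with morphisms of degree $0$. The \emph{asymptotic Hecke category} is $\cC$ with the product
\[
K\bullet L=H^{-a}(K*L),
\]
computed in $\cH_c$.
\end{construction}

The set of objects of $\cC$ is closed under $K\mapsto K^\vee$. We will use the following properties, all read in $\cH_c$. See \cite[\S11]{LY} and \cite[\S5]{EW}.
\begin{enumerate}
\item[(H1)] For $K,L\in\cC$ we have $H^i(K*L)=0$ if $|i|>a$. Hence there is a canonical morphism $K_1\bullet\dots\bullet K_k\to K_1*\dots*K_k$ of degree $-(k-1)a$. Every morphism of this degree from an object of $\cC$ factors uniquely through it.
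\item[(H2)] The category $\cC$ is an indecomposable multifusion category. Its unit $\one_c$ has a morphism $\one_c\to\one$ of degree $a$ that induces the unit constraints. Every morphism of degree $a$ from an object of $\cC$ to $\one$ factors uniquely through it.
\item[(H3)] Let $\eta\in\Hom^2(\one,\one)$ be the class of an ample equivariant line bundle on $G/B$. Then $1_K*\eta^a*1_L$ induces an isomorphism $H^{-a}(K*L)\to H^a(K*L)$.
\end{enumerate}
Property (H3) is the relative hard Lefschetz theorem \cite[5.4.10]{BBD}. Since only even shifts occur in products of the $\IC_{w,\lambda}$, the category $\cC$ is $\ZZ/2$-graded, with $B_{w,\lambda}$ of parity $|w|-a$. If $c$ is $\sigma$-stable, then $\sigma$ acts on $\cC$ and preserves this grading.

\section{The center of the asymptotic Hecke category}\label{sec:center}

We describe central objects by the functors they represent. This is the form in which geometry provides them.

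\subsection{Twisted traces}

\begin{definition}
Let $\alpha$ be a monoidal autoequivalence of a rigid linear monoidal category. An \emph{$\alpha$-trace} is a linear functor $T$ with natural isomorphisms
\[
r_{K,L}\colon T(K\otimes L)\to T(\alpha L\otimes K)
\]
such that $r_{K,L\otimes M}=r_{\alpha M\otimes K,L}\circ r_{K\otimes L,M}$ and $r_{K,\one}=\id$. Unless stated otherwise, it takes values in finite-dimensional vector spaces. We put $\theta_K=r_{\one,K}$. This is an isomorphism of traces $\theta\colon T\to T\alpha$.
\end{definition}

Let $\varphi\colon\alpha L\otimes K\to K'\otimes L$ be a morphism. Write it as
\begin{equation}\label{eq:presentation}
\varphi=(\alpha v\otimes1)\circ(1\otimes\psi),\qquad v\colon L\otimes M\to\one,\quad \psi\colon K\to\alpha M\otimes K'\otimes L.
\end{equation}
For example, $M$ may be the dual of $L$, with $v$ the evaluation and $\psi$ the \emph{mate} of $\varphi$. Define
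\begin{equation}\label{eq:e}
e(\varphi)=T(1\otimes v)\circ r^{-1}_{K'\otimes L,M}\circ T(\psi)\colon\ T(K)\to T(K').
\end{equation}
Any $v$ factors through the evaluation and $r$ is natural, so $e(\varphi)$ does not depend on the presentation \eqref{eq:presentation}.

There is a mirror image of this construction. Write $\varphi\colon L'\otimes K\to\alpha K\otimes L$ as $(1\otimes v)\circ(\psi\otimes1)$, with $v\colon M\otimes K\to\one$ and $\psi\colon L'\to\alpha K\otimes L\otimes M$. Define
\begin{equation}\label{eq:eprime}
e'(\varphi)=T(\alpha v\otimes1)\circ r_{\alpha K\otimes L,M}\circ T(\psi)\colon\ T(L')\to T(L).
\end{equation}

\begin{lemma}\label{lem:density}
Let $T_1,\dots,T_k$ be pairwise non-isomorphic simple $\alpha$-traces on a multifusion category. Then every element of $\bigoplus_i\Hom(T_i(K),T_i(K'))$ has the form $e(\varphi)$ for some $L$ and $\varphi$. The same holds for $e'$.
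\end{lemma}

\begin{proof}
Using $L_1\oplus L_2$ and $L_1\otimes L_2$, we see that the operators $e(\varphi)$ are closed under sums and compositions. They include the maps $T(f)$, for $L=\one$, and the maps $r^{-1}$, for $\psi$ a coevaluation. A subfunctor stable under all $r^{-1}$ is a subtrace, by a dimension count, since $\alpha$ has finite order on isomorphism classes. So the $T_i$ are pairwise non-isomorphic simple modules for these operators, and the density theorem applies. The argument for $e'$ is its mirror image.
\end{proof}

Now let $m\geq0$ and $\tau=\sigma^m$. A morphism
\begin{equation}\label{eq:square}
\varphi\colon\sigma L\otimes K\to\tau K\otimes L
\end{equation}
can be evaluated in two ways. For a $\sigma$-trace $T$, and for a $\tau$-trace $T'$ with an isomorphism of traces $\kappa\colon T'\to T'\sigma$, put
\[
t_T(\varphi)=\tr\bigl(\theta^{-m}e(\varphi)\mid T(K)\bigr),\qquad
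t'_{T'}(\varphi)=\tr\bigl(e'(\varphi)\kappa\mid T'(L)\bigr).
\]
If $K$ or $L$ is a direct sum, both numbers are sums over the diagonal blocks of $\varphi$, by naturality.

\subsection{The crossed $S$-matrix}

Let $c$ be $\sigma$-stable. Each diagonal component of $\cC$ is an extension, by a finite group, of a diagonal component of the asymptotic category of a Weyl group \cite{LY}. It therefore has integral Frobenius--Perron dimension \cite{BFO,Ost}. So $\cC$ has a unique spherical structure with positive dimensions; see \cite[Propositions 8.23 and 8.24]{ENO}, and \cite{Sch} for the passage to the other components. By uniqueness, $\sigma$ preserves it. Let $\nu$ be the number of simple summands of $\one_c$. The sum of the squared dimensions of the simple objects is the same number $D$ in each of the $\nu^2$ components.

The twisted center $\cZ_\alpha(\cC)$ consists of objects $X$ with a half-braiding $\beta^X_L\colon X\bullet L\to\alpha L\bullet X$. For $\alpha=\id$ this is $\cZ(\cC)$. Using the spherical structure, the half-braiding makes $\Hom(X,-)$ an $\alpha$-trace, and every $\alpha$-trace arises in this way from a unique $X$. In these terms:
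\begin{itemize}
\item $e(\varphi)$ sends $h$ to the partial trace over $L$ of $\varphi\circ(1\bullet h)\circ\beta^X_L$;
\item for $\alpha=\id$, the operator $e'(\varphi)$ sends $h$ to the partial trace over $K$ of $\varphi\circ(h\bullet1)\circ(\beta^X_K)^{-1}$.
\end{itemize}
An isomorphism $\kappa\colon\sigma Y\to Y$ in $\cZ(\cC)$ corresponds to the isomorphism of traces $h\mapsto\sigma(h)\kappa^{-1}$.

\begin{definition}\label{def:S}
Let $Y\in\cZ(\cC)$ and $X\in\cZ_\sigma(\cC)$ be simple, and let $\kappa\colon\sigma Y\to Y$ be an isomorphism. The \emph{crossed $S$-matrix} has entries
\[
S(Y,X)=\nu^{-1}\tr\bigl(\beta^Y_X\circ(\kappa\bullet1)\circ\beta^X_Y\mid X\bullet Y\bigr),
\]
where the trace is summed over all components.
\end{definition}

For $\sigma=\id$ and $\kappa=\id$ this is the usual $S$-matrix; compare \cite{De17}. Choose a $\kappa$ for each $\sigma$-stable simple object of $\cZ(\cC)$.

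\begin{lemma}\label{lem:S}
Let $m=0$. For $Y$ as above and simple $K\in\cC$, put $\varphi_K=\beta^Y_K\circ(\kappa\bullet1)\colon\sigma Y\bullet K\to K\bullet Y$. For simple $X\in\cZ_\sigma(\cC)$ and $\sigma$-stable simple $Y'\in\cZ(\cC)$ we have
\[
\sum_K\dim(K)\,t_X(\varphi_K)=\nu S(Y,X),\qquad
\sum_K\dim(K)\,t'_{Y'}(\varphi_K)=\nu D\,\delta_{Y,Y'}.
\]
\end{lemma}

\begin{proof}
By naturality of $\beta^Y$, the operator $e(\varphi_K)$ on $\Hom(X,K)$ is composition with the partial trace over $Y$ of $\beta^Y_X(\kappa\bullet1)\beta^X_Y$. This partial trace is an endomorphism of $X$ in $\cZ_\sigma(\cC)$, hence a scalar. The first sum is this scalar times the total dimension of $X$, which is $\nu S(Y,X)$.

For $h\in\Hom_\cC(Y',Y)$, let $\Pi(h)$ be $(\nu D)^{-1}$ times the sum over $K$ of $\dim(K)$ times the partial trace of $\beta^Y_K(h\bullet1)(\beta^{Y'}_K)^{-1}$. This is the standard projection onto $\Hom_{\cZ(\cC)}(Y',Y)$, see \cite[Lemma 2.2]{BK}. The second sum is $\nu D$ times the trace of $h\mapsto\Pi(\kappa\,\sigma(h)\,\kappa'^{-1})$. This map vanishes if $Y'\not\simeq Y$. If $Y'=Y$, it has image $\CC\cdot\id$ and fixes $\id$.
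\end{proof}

\subsection{Character sheaves and representations}\label{sub:sheaves}

Following \cite{Lu17}, we treat both at once. Fix $m\geq0$, and for $g\in G$ write $\gamma=gF^m$. Define a complex on $G$ by
\[
\ch_m(K)=\mathrm{pr}_{G*}\,\mu^*K,\qquad \mu\colon\cB\times G\to\cB\times\cB,\quad (b,g)\mapsto(b,\gamma b).
\]
Pull back along the universal homeomorphism $(b_0,b_1,g)\mapsto(b_1,\gamma b_0,g)$, and use the equivariance of $L$. This gives isomorphisms
\[
r\colon\ch_m(K*L)\to\ch_m(\tau L*K),
\]
which make $\ch_m$ a $\tau$-trace with values in complexes on $G$. There is also an isomorphism $F^*\ch_m(K)\simeq\ch_m(\sigma K)$ compatible with $r$. For $m=1$, the stalk at $1$ is the complex of $G^F$-modules
\[
R(K)=R\Gamma(\cB,(\id,F)^*K).
\]
On it, $\theta$ is pullback by $F$.

Let $\CS_m$ be the set of simple constituents of the complexes $\ch_m(K)$, shifted so that $A[\dim G]$ is perverse. For $m=0$ these are character sheaves. For $m\geq1$ they are local systems, which we identify with irreducible representations of $G^{F^m}$ by taking the stalk at $1$. By the choice of $n$, all $F$-stable character sheaves and all $F$-stable irreducible representations of $G^{F^m}$ occur. In particular $\CS_1=\Irr(G^F)$.

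For $A\in\CS_m$, let $T_A^i(K)$ be the multiplicity space of $A[-i]$ in the perverse cohomology of $\ch_m(K)$. Put $T_A^i(K(j))=T_A^{i+j}(K)$. Then $T_A$ is a graded $\tau$-trace on $\cH$.

\begin{theorem}[Lusztig {\cite[Theorem 6.13]{Lu16}, \cite[Theorem 7.3]{Lu17}}; see also {\cite[\S\S11--12]{LY}}]\label{thm:lusztig}
Let $m\geq0$.
\begin{enumerate}
\item Each $A\in\CS_m$ has a cell $c$ such that $T_A$ is nonzero on $c$ and vanishes on all cells $c'\not\geq c$. The cell $c$ is $\tau$-stable. For $K\in\cC^c$, the space $T_A(K)$ lies in degrees $[-a,a]$.
\item Put $\bar T_A=T_A^{-a}|_{\cC^c}$. Then $A\mapsto\bar T_A$ is a bijection from the elements of $\CS_m$ with cell $c$ to the isomorphism classes of simple $\tau$-traces on $\cC^c$.
\end{enumerate}
\end{theorem}

In (2), the trace structure is the restriction of $r$ to the lowest degree. This makes sense because, by (1) and (H1),
\begin{equation}\label{eq:lowest}
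\bar T_A(K_1\bullet\dots\bullet K_k)=T_A^{-ka}(K_1*\dots*K_k).
\end{equation}

\begin{remark}
Lusztig states (2) in terms of the left adjoint $\zeta$ of $\ch_m$, and truncates convolution at the top. The translation is as follows. The top truncation $X_A$ of $\zeta(A)$ represents $\bar T_A$. The complexes $\zeta(A)*M$ and $\tau M*\zeta(A)$ are both the direct image with proper support, along $g$, of $A(g)\otimes M(\gamma b,b')$. This identification induces his half-braiding on $X_A$. For $M=L^\vee$ it also induces $r$, through
\begin{align*}
\Hom(A,\ch_m(K*L))&=\Hom(\zeta(A)*L^\vee,K),\\
\Hom(A,\ch_m(\tau L*K))&=\Hom(\tau L^\vee*\zeta(A),K).
\end{align*}
After truncation the adjunction reads $\Hom(X,K\bullet L)=\Hom(H^a(X*L^\vee),K)$. So half-braidings on $X$ for the top truncation are the same as trace structures on $\Hom(X,-)$, and morphisms correspond by Yoneda's lemma.
\end{remark}

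The even and odd parts of a trace on $\cC$ are subtraces, so $\bar T_A$ is supported in a single parity. We put $\varepsilon_A=(-1)^{|w|-a}$ for any $B_{w,\lambda}\in c$ with $\bar T_A(B_{w,\lambda})\neq0$.

An isomorphism $\kappa\colon F^*A\to A$ induces the isomorphism of traces $T_A\to T_A\sigma$ given by $h\mapsto F^*h\circ\kappa^{-1}$. By Theorem \ref{thm:lusztig}, $A$ is $F$-stable if and only if $c$ is $\sigma$-stable and $\bar T_A\simeq\bar T_A\sigma$. In that case the choices of $\kappa$ on the two sides correspond bijectively. We write $t_\rho$, $t'_A$ and $S(A,\rho)$ for the quantities attached to $\bar T_\rho$ and $\bar T_A$.

Choose a $\kappa$ for each $F$-stable $A\in\CS_m$, and put $\chi_A(g)=\str(\kappa\mid A_g)$ for $g\in G^F$. Here $\str$ is the alternating trace on cohomology. For $m\geq1$ and suitable $\kappa$, the function $g\mapsto\chi_A(g^{-1})$ is the Shintani descent of the dual of the representation $A_1$.

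For every $m\geq0$, the $\chi_A$ form an orthogonal basis of the class functions on $G^F$. For $m\geq1$ this holds because Shintani descent is an isometry. For $m=0$ it is \cite[\S25]{CS}, completed by \cite{Lu12}.

\section{A fixed point formula}\label{sec:fixed}

A morphism of the shape \eqref{eq:square} gives an operator $e(\varphi)\colon R(K)\to R(\tau K)$ and a morphism $e'(\varphi)\colon F^*\ch_m(L)\to\ch_m(L)$. We show that they define the same class function.

\begin{proposition}\label{prop:fixed}
Let $K$ and $L$ be direct summands of complexes attached to spans, and let $\varphi\colon\sigma L*K\to\tau K*L$ be a morphism of degree $0$. For all $g\in G^F$ we have
\begin{equation}\label{eq:fixed}
\str\bigl(g\,\theta^{-m}e(\varphi)\mid R(K)\bigr)=\str\bigl(e'(\varphi)\mid\ch_m(L)_g\bigr).
\end{equation}
\end{proposition}

The proof uses Borel--Moore homology. For a morphism $f\colon X\to Y$ of smooth Deligne--Mumford stacks and any $Z\to Y$, there is a refined Gysin map $H^{\mathrm{BM}}_*(Z)\to H^{\mathrm{BM}}_*(Z\times_YX)$. These maps are compatible with composition, with proper pushforward and with transversal base change of $f$, and any two of them commute; see \cite[Chapters 6 and 19]{Ful} and \cite{Ols}. To \emph{impose} the equality of two points of $Y$ means to apply the Gysin map of the diagonal of $Y$. Morphisms between proper direct images of constant sheaves from smooth stacks are Borel--Moore classes on fiber products, and they compose by convolution \cite[\S8.6]{CG}.

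\begin{proof}
Extending $\varphi$ by zero changes neither side, so we may assume $K=K_P$ and $L=K_Q$. Write $\doteq$ for equality up to a nonzero factor that depends only on $G$, $F$, $m$, $n$, $\dim P$ and $\dim Q$.

It suffices to prove \eqref{eq:fixed} with $\doteq$. Indeed, $\IC_{1,1}$ is a summand of the complex of the span $\cB\times\mathbb{P}^i$ for every $i\geq0$. For $K=L=\IC_{1,1}$, $\varphi=\id$ and $g=1$, both sides equal $|(G/B)^F|$. So the factor is always $1$.

\smallskip
\emph{Step 1: two correspondences.} Identify $\sigma K_Q=K_Q$ and $\tau K_P=K_P$. Then $\varphi$ gives a Borel--Moore class of degree $2(\dim P+\dim Q-d)$ on $Z=QP\times_{\cB\times\cB}PQ$. A point of $Z$ is a square
\[
\begin{array}{ccc}
b_1&\xrightarrow{\ x_0\ }&b_2\\[2pt]
{\scriptstyle y_0}\big\downarrow&&\big\downarrow{\scriptstyle y_1}\\[2pt]
b_3&\xrightarrow{\ x_1\ }&b_4
\end{array}
\qquad x_0,x_1\in P,\quad y_0,y_1\in Q .
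\]
Consider the equations
\[
\text{(i)}\quad y_1=F(y_0)\ \text{ on }Z,\qquad\qquad\text{(ii)}\quad x_1=\gamma x_0\ \text{ on }Z\times G .
\]
Introduce the smooth stacks
\[
P^\circ=\{x\in P\mid t(x)=Fs(x)\},\qquad \tilde Q=\{(y,g)\in Q\times G\mid t(y)=\gamma s(y)\}.
\]
The cohomology of $R(K)$ is $H^*(P^\circ)$, and $\ch_m(L)$ is the direct image of the constant sheaf under $\tilde Q\to G$.

Equation (i) forces $x_0,x_1\in P^\circ$. Imposing it on $\varphi$ and pushing forward gives an operator $E(\varphi)$ on $H^*(P^\circ)$, with source variable $x_1$ and target variable $x_0$. Equation (ii) forces $(y_0,g),(y_1,g)\in\tilde Q$. Imposing it on $\varphi\times[G]$ and pushing forward gives an endomorphism $E'(\varphi)$ of $\ch_m(L)$, with source variable $y_0$ and target variable $y_1$. We claim that
\begin{equation}\label{eq:EE}
e(\varphi)\doteq E(\varphi),\qquad e'(\varphi)\doteq E'(\varphi).
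\end{equation}

The definition of $E'$ makes sense when $y_0$ and $y_1$ lie in different spans $Q_0$ and $Q$, and $\varphi$ has any even degree. Let $\psi$ be a morphism of even degree from the complex of another span to $K_{Q_0}$. The class of $\varphi\circ(\psi*1)$ is obtained from $\psi\times\varphi$ by imposing the equality of the two points of $Q_0$ and pushing forward. The class of $E'(\varphi)\circ\ch_m(\psi)$ is obtained from $\psi\times E'(\varphi)$ in the same way. Since Gysin maps commute,
\[
E'(\varphi\circ(\psi*1))=E'(\varphi)\circ\ch_m(\psi).
\]
The same identity holds for $e'$ by \eqref{eq:eprime}. Taking for $\psi$ the mate of $\varphi$, we reduce to $Q_0=PQP^\vee$ and $\varphi=1*1*\ev$.

This $\varphi$ is the fundamental class of the stack of triples $(x_0,y_1,x')\in PQP^\vee$, mapped to $Z$ by setting $x_1=x'$. Equation (ii) cuts out $P\times_\cB\tilde Q$, which is smooth of the expected dimension. So $E'(\varphi)$ is pullback along
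\[
(x_0,y_1,g)\mapsto(x_0,y_1,\gamma x_0,g),
\]
followed by pushforward to $\tilde Q$. On the other hand, $r$ is pullback along $(x',x_0,y_1,g)\mapsto(x_0,y_1,\gamma x',g)$. The evaluation restricts to $x'=x_0$ and pushes forward, and $\tau(\ev)\doteq\ev$. This proves the second formula in \eqref{eq:EE}.

For the first, the mirror image of this reduction leads to $\varphi=\ev*1*1$, with $x_1\in Q^\vee PQ$. Equation (i) cuts out $Q\times_\cB P^\circ$ transversally. So $E(\varphi)$ is pullback along $(y',x)\mapsto(y',x,Fy')$, followed by pushforward to $P^\circ$. Here $r$ is pullback along $(y',x,y)\mapsto(x,y,Fy')$. Hence $E(\varphi)\circ r$ and $R(1*\ev)$ differ only by the degree of the relative Frobenius $(y',x)\mapsto(x,Fy')$ over $P^\circ$. This degree is $q^{\dim Q-d}$, and \eqref{eq:EE} follows.

\smallskip
\emph{Step 2: a zero-cycle.} Let $\cS\to\cB$ be the stabilizer group scheme. Its fiber at $b$ consists of an element of $G$ together with an isomorphism from its translate of $b$ to $b$. It is smooth of relative dimension $\dim G-d$.

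Impose both (i) and (ii) on $\varphi\times[G]$. On the resulting stack, $b_4$ is identified both with $F(g)F^{m+1}b_1$ and with $gF^{m+1}b_1$. The discrepancy is an element $h\in\cS_{F^{m+1}b_1}$ lying over $g^{-1}F(g)$. Impose further
\[
\text{(iii)}\quad h=1,
\]
by applying the Gysin map of the identity section of $\cS$. The result is a class $\xi$ of degree $0$ on a proper stack lying over $G^F$. Let $\xi_g$ be the degree of its part over $g$. We show that both sides of \eqref{eq:fixed} are $\doteq\xi_g$.

We use the following observation. Let $Y\to Y_0$ be a torsor under a pullback of $\cS$, with $Y_0$ smooth. Imposing the equality of two points of $Y$ is the same as imposing the equality of their images in $Y_0$, and then imposing that their ratio is $1$. Indeed, the diagonal factors as $Y\to Y\times_{Y_0}Y\to Y\times Y$. The two maps are transversal base changes of the identity section and of the diagonal of $Y_0$.

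\smallskip
\emph{Step 3: the right-hand side.} Apply the observation to the torsor $\tilde Q\to Q$ and the points $(y_1,g)$ and $(Fy_0,Fg)$. It shows that (i) and (iii) together impose the equality of these points. So $\xi_g$ is the part over $g$ of the intersection number, in $\tilde Q\times\tilde Q$, of $E'(\varphi)$ with the graph of Frobenius.

This is the Lefschetz--Verdier local term over $g$ of the composite of the two correspondences. Local terms commute with the proper pushforward to $G$. For a Frobenius correspondence on $G$, the local term is the trace on the stalk. For these facts see \cite{Var}, applied to coarse moduli spaces. With \eqref{eq:EE}, we obtain $\xi_g\doteq\str(e'(\varphi)\mid\ch_m(L)_g)$.

\smallskip
\emph{Step 4: the left-hand side.} Now impose (i) first. After pushing forward we have the class $E(\varphi)\times[G]$ on $P^\circ\times P^\circ\times G$. Consider the torsor
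\[
\tilde P=\{(x,g')\in P\times G\mid t(x)=g'Fs(x)\}\longrightarrow P
\]
and its two points $(x_1,1)$ and $(\gamma x_0,\,gF(g)^{-1})$. Once (ii) holds, their ratio is $gh^{-1}g^{-1}$. So (ii) and (iii) together impose the equality of these two points.

The locus in $P^\circ\times P^\circ\times G$ where they agree is
\[
\{(\gamma x_0,x_0,g)\mid x_0\in P^\circ,\ g\in G^F\}.
\]
It is smooth, because the Lang map is \'etale. Its codimension is $\dim P^\circ+\dim G=\dim\tilde P$, so the intersection is transversal. Therefore $\xi_g$ is the intersection number, in $P^\circ\times P^\circ$, of $E(\varphi)$ with the graph of $\gamma$. By the Lefschetz formula it equals $\str(\gamma_*E(\varphi))$. Finally $\gamma_*=g\,F^m_*\doteq g\,\theta^{-m}$, and \eqref{eq:EE} completes the proof.
\end{proof}

\section{Almost characters}\label{sec:almost}

We now transfer Proposition \ref{prop:fixed} to the asymptotic Hecke category and deduce the two theorems.

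\subsection{Passing to the lowest degree}

Let $c$ be a $\sigma$-stable cell, and let $K,L\in\cC$ be simple.

\begin{lemma}\label{lem:lift}
Every morphism $\bar\varphi\colon\sigma L\bullet K\to\tau K\bullet L$ of $\cC$ has a lift $\varphi\colon\sigma L*K\to\tau K*L$ of degree $0$ in $\cH$ with the following properties.
\begin{enumerate}
\item For $\rho\in\Irr(G^F)$ with cell $c$, the operator $e(\varphi)$ on $T_\rho(K)$ vanishes outside degree $-a$. In degree $-a$ it equals $e(\bar\varphi)$.
\item For $A\in\CS_m$ with cell $c$, the operator $e'(\varphi)$ on $T_A(\sigma L)$ vanishes outside degree $-a$. In degree $-a$ it equals $e'(\bar\varphi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All these traces factor through $\cH_c$, and morphisms of $\cH_c$ lift to $\cH$. So we work in $\cH_c$. Let $\varphi_0$ be the composite
\[
\sigma L*K\to H^a(\sigma L*K)\to\sigma L\bullet K\xrightarrow{\ \bar\varphi\ }\tau K\bullet L\to\tau K*L,
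\]
where the second arrow is the inverse of the isomorphism in (H3). It has degree $-2a$. Put
\[
\varphi=\varphi_0\circ(1_{\sigma L}*\eta^a*1_K).
\]
Then $\varphi$ has degree $0$ and $H^{-a}(\varphi)=\bar\varphi$.

Let $T=T_\rho$, and let $\psi\colon K\to\sigma L^\vee*\tau K*L$ be the mate of $\varphi_0$. The mate of $\varphi$ is $\psi\circ(\eta^a*1_K)$. So $e(\varphi)$ factors through $T(\eta^a*1_K)$, which raises degrees by $2a$. Since $T(K)$ lies in degrees $[-a,a]$, the operator $e(\varphi)$ vanishes outside degree $-a$.

To compute it in that degree, put
\[
v=\ev\circ(1_L*\sigma^{-1}(\eta^a)*1_{L^\vee})\colon\ L*L^\vee\to\one,
\]
a morphism of degree $2a$. The interchange law gives $\psi\circ(\eta^a*1)=(\eta^a*1)\circ\psi$. Together with the naturality of $r$, this yields
\begin{equation}\label{eq:two}
\varphi=(\sigma v*1)\circ(1*\psi),\qquad e(\varphi)=T(1*v)\circ r^{-1}\circ T(\psi).
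\end{equation}
The morphism $\psi$ has degree $-2a$. By (H1) it comes from a morphism $\bar\psi\colon K\to\sigma L^\vee\bullet\tau K\bullet L$ of $\cC$. The restriction of $v$ to $L\bullet L^\vee$ has degree $a$. By (H2) it comes from a morphism $\bar v\colon L\bullet L^\vee\to\one_c$. Restrict \eqref{eq:two} to the lowest degree, using \eqref{eq:lowest}. We obtain
\[
\bar\varphi=(\sigma\bar v\bullet1)\circ(1\bullet\bar\psi),\qquad
e(\varphi)|_{\bar T(K)}=\bar T(1\bullet\bar v)\circ r^{-1}\circ\bar T(\bar\psi).
\]
The first formula is a presentation \eqref{eq:presentation} of $\bar\varphi$. So the right-hand side of the second is $e(\bar\varphi)$, which proves (1).

Part (2) is the mirror image, for the same $\varphi$. Let $\psi'\colon\sigma L\to\tau K*L*K^\vee$ be the other mate of $\varphi_0$. The corresponding mate of $\varphi$ is $\psi'\circ(1_{\sigma L}*\eta^a)$, which gives the vanishing. With $v'=\ev\circ(1_{K^\vee}*\eta^a*1_K)$ we have
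\[
\varphi=(1*v')\circ(\psi'*1),\qquad e'(\varphi)=T_A(\tau v'*1)\circ r\circ T_A(\psi').
\]
Restricting to the lowest degree gives $e'(\bar\varphi)$ as before.
\end{proof}

\begin{theorem}\label{thm:cell}
Let $m\geq0$, let $c$ be a $\sigma$-stable cell, and let $\bar\varphi\colon\sigma L\bullet K\to\tau K\bullet L$ be a morphism of $\cC^c$. Then
\begin{equation}\label{eq:cell}
\sum_\rho\varepsilon_\rho\,t_\rho(\bar\varphi)\,\rho=\sum_A\varepsilon_A\,t'_A(\bar\varphi)\,\chi_A ,
\end{equation}
where $\rho\in\Irr(G^F)$ and the $F$-stable $A\in\CS_m$ run over the elements with cell $c$.
\end{theorem}

\begin{proof}
Let $V_c$ and $V'_c$ be the spans of these $\rho$ and of these $\chi_A$. We prove \eqref{eq:cell} and the equality $V_c=V'_c$ together, by induction on the order of the $\sigma$-stable cells. Thus we may assume
\[
V_{<c}\coloneqq\bigoplus_{c'<c}V_{c'}=\bigoplus_{c'<c}V'_{c'} .
\]

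By additivity we may take $K$ and $L$ simple. Choose $\varphi$ as in Lemma \ref{lem:lift}. By Construction \ref{con:spans}, Proposition \ref{prop:fixed} applies to the complexes underlying $K$ and $L$. Decompose its left-hand side into irreducible characters. Decompose its right-hand side along the perverse cohomology of $\ch_m(L)$, where only $F$-stable constituents contribute. By Theorem \ref{thm:lusztig}, only cells $c'\leq c$ occur.

By Lemma \ref{lem:lift}, the terms with cell $c$ are those displayed in \eqref{eq:cell}. The signs arise because degree $-a$ for $B_{w,\lambda}$ is cohomological degree $|w|-a$ for $\IC_{w,\lambda}$. Hence the two sides of \eqref{eq:cell} differ by an element of $V_{<c}$. Both sides are orthogonal to $V_{<c}$, since the $\rho$ and the $\chi_A$ are orthogonal bases. So they are equal.

By Theorem \ref{thm:lusztig} and Lemma \ref{lem:density}, the numbers $t_\rho(\bar\varphi)$ can be prescribed arbitrarily, and so can the numbers $t'_A(\bar\varphi)$. Therefore $V_c=V'_c$.
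\end{proof}

\subsection{The transition matrix}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
Take $m=0$, and let $Y\in\cZ(\cC)$ represent $\bar T_A$. Apply Theorem \ref{thm:cell} to the morphisms $\varphi_K$ of Lemma \ref{lem:S}, multiply by $\dim(K)$, and sum over the simple objects $K$. By that lemma,
\[
\nu\sum_\rho\varepsilon_\rho\,S(A,\rho)\,\rho=\nu D\,\varepsilon_A\,\chi_{A,\kappa}. \qedhere
\]
\end{proof}

\begin{example}
Let $G=\mathrm{SL}_2$ with $q$ odd, and let $\lambda$ be the quadratic character. The objects $B_{1,\lambda}$ and $B_{s,\lambda}$ form a cell with $a=0$ and $D=2$, and the second object is odd. The cell contains two characters $\rho_1,\rho_2$ of degree $(q+1)/2$, with $\varepsilon=1$. It also contains two characters $\rho_3,\rho_4$ of degree $(q-1)/2$, with $\varepsilon=-1$. For the unit object of the center, Theorem \ref{thm:matrix} gives
\[
\chi_A=\tfrac12(\rho_1+\rho_2-\rho_3-\rho_4).
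\]
This is the average of the two Deligne--Lusztig characters attached to $\lambda$, as expected.
\end{example}

\subsection{Shintani descent}

\begin{proof}[Proof of Theorem \ref{thm:shintani}]
There are finitely many $\sigma$-stable cells, so we may treat one cell $c$ at a time.

We first trivialize a power of $\sigma$ on $\cC$. A multifusion category has finitely many monoidal autoequivalences up to isomorphism \cite[Theorem 2.31]{ENO}. So there is a monoidal isomorphism $\iota_0\colon\sigma^k\to\id$ for some $k\geq1$. Conjugation by $\sigma$ acts on the set of such isomorphisms, with $\sigma^k$ acting trivially. Their horizontal products do not depend on the order of the factors. The product of the $k$ conjugates of $\iota_0$ is therefore a monoidal isomorphism $\iota\colon\sigma^{m_1}\to\id$ that commutes with $\sigma$, where $m_1=k^2$.

For $\rho$ with cell $c$, the composite $\bar T_\rho(\iota)\circ\theta^{m_1}$ is an automorphism of the simple trace $\bar T_\rho$. It is thus a scalar $\omega_\rho$.

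Let $m=jm_1$ with $j\geq1$. The isomorphism $\iota^j$ identifies $\tau$-traces with $\id$-traces, compatibly with $\sigma$. By Theorem \ref{thm:lusztig} we obtain a bijection $A\mapsto A_m$ between the $F$-stable elements of $\CS_0$ and of $\CS_m$ with cell $c$. It satisfies $\varepsilon_{A_m}=\varepsilon_A$, and we choose the isomorphisms $\kappa$ compatibly.

The same isomorphism $\iota^j$ identifies $\Hom(\sigma L\bullet K,\tau K\bullet L)$ with $\Hom(\sigma L\bullet K,K\bullet L)$. Under this identification $t'_{A_m}=t'_A$, while the functional $t_\rho$ for $m$ is $\omega_\rho^{-j}$ times the one for $0$. By Lemma \ref{lem:density}, there is a $\bar\varphi$ with $t'_{A'}(\bar\varphi)=\delta_{A,A'}$ for all $A'$. Applying Theorem \ref{thm:cell} to it, for $0$ and for $m$, gives
\begin{equation}\label{eq:omega}
\langle\chi_{A_m},\rho\rangle=\omega_\rho^{-j}\,\langle\chi_A,\rho\rangle
\end{equation}
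for all $\rho$ with cell $c$. Characters of other cells occur in neither function.

Suppose that $\rho_1$ and $\rho_2$ both occur in $\chi_A$. We claim that $\omega_{\rho_1}/\omega_{\rho_2}$ is a root of unity. Rescale $\chi_{A_m}$ to a function $f$ such that $g\mapsto f(g^{-1})$ is the Shintani descent of an irreducible character of $G^{F^m}\rtimes\ZZ/m$. Then the numbers $|G^F|\langle f,\rho_i\rangle$ are algebraic integers. Every Galois conjugate of $f$ is a function of the same kind and has norm $1$. So all conjugates of these numbers have absolute value at most $|G^F|$.

The ratio $\langle f,\rho_1\rangle/\langle f,\rho_2\rangle$ therefore has Weil height bounded independently of $j$. By \eqref{eq:omega}, it is a fixed nonzero constant times $(\omega_{\rho_2}/\omega_{\rho_1})^j$. Hence $\omega_{\rho_2}/\omega_{\rho_1}$ is an algebraic number of height $0$, and the claim follows from Kronecker's theorem.

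If $j$ is divisible by the orders of these finitely many roots of unity, then \eqref{eq:omega} shows that $\chi_{A_m}$ is proportional to $\chi_A$ for every $A$. The functions $g\mapsto\chi_{A_m}(g^{-1})$ are, up to scalars, the Shintani descents. Since pullback by $g\mapsto g^{-1}$ permutes the $F$-stable character sheaves, this proves the theorem.
\end{proof}

\end{document}
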